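\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand\eps{\varepsilon}
\newcommand\Prb{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cT{\mathcal{T}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{defn}{Definition}
\newtheorem{question}{Question}

\title{Random Point Sets and Rough Isometries of Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take two independent Poisson processes of the same intensity in a finite-dimensional normed space. We prove that they are almost surely roughly isometric, and that the multiplicative constant can be any number greater than $1$, although never $1$ itself. It follows that two independent site percolations on $\Z^d$ are roughly isometric for every $d$. This answers a question of Szegedy, whose one-dimensional version was settled by Basu and Sly.

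The main step is to construct a homeomorphism of $\R^d$, differing from the identity by a map of arbitrarily small Lipschitz constant, that carries one process to within a bounded distance of the other.
\end{abstract}
\maketitle

\section{Introduction}

Two independent samples of the infinite Erd\H{o}s--R\'enyi graph are almost surely isomorphic. Bonato and Janssen~\cite{BJ} asked how much of this uniqueness survives in the presence of geometry. They fix a countable dense set in a normed space and join points at distance less than $1$ at random. Balister, Bollob\'as, Gunderson, Leader and Walters~\cite{BBGLW} proved that, in finite dimensions and for a typical dense set, the graph is unique only when the space is $\ell_\infty^d$. The obstruction is that an isomorphism must be a \emph{step-isometry}, meaning that it preserves the integer part of every distance, and such maps are very rigid. Infinite-dimensional spaces were later studied in~\cite{BJQ,BWZ}.

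One of the constructions of a typical dense set in~\cite{BBGLW} is to superpose infinitely many Poisson processes. Here we ask the uniqueness question for a single process, the vertex set of the classical random geometric graph. Two samples cannot agree on small scales, so the question is whether they agree on large ones.

\begin{defn}
Let $M\ge1$. A map $f\colon X\to Y$ between subsets of normed spaces is an \emph{$M$-rough isometry} if, for some $C$, every point of $Y$ is within $C$ of $f(X)$ and
\[
M^{-1}\|x-x'\|-C\le\|f(x)-f(x')\|\le M\|x-x'\|+C
\]
for all $x,x'\in X$. The sets are \emph{roughly isometric} if there is such a map for some $M$.
\end{defn}

Thus a step-isometry is a $1$-rough isometry. In general, an $M$-rough isometry compares the geometric graphs of all large radii at once, up to a factor close to $M$ in the radius. A Poisson process is not roughly isometric to the space containing it, since it has arbitrarily large holes. These occur in all shapes and arrangements, and a rough isometry between two samples has to pair them all off.

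The history of the problem is recorded by Peled~\cite{Peled}. Ab\'ert asked whether the infinite clusters of two independent percolations on a Cayley graph are roughly isometric. Szegedy proposed first deciding this for two site percolations on $\Z^2$, viewed simply as subsets of the plane, and then, as this too seemed hard, on $\Z$. The question for $\Z$ was also raised by Benjamini. After partial results in~\cite{Peled}, it was answered positively by Basu and Sly~\cite{BS}, with a large constant $M$. In higher dimensions, Basu, Sidoravicius and Sly~\cite{BSS} proved that one Bernoulli field has a Lipschitz embedding into another. To our knowledge the rough isometry problem has remained open for every $d\ge2$.

Our main result solves it in all dimensions, with the best possible multiplicative constant. All Poisson processes in this paper are homogeneous, and all spaces are non-zero.

\begin{theorem}\label{t:main}
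Let $X$ and $Y$ be independent Poisson processes in finite-dimensional normed spaces $V$ and $W$, having on average $a$ and $b$ points in the respective unit balls. Then the following hold almost surely.
\begin{enumerate}[(i)]
\item $X$ and $Y$ are roughly isometric if and only if $\dim V=\dim W$.
\item $X$ and $Y$ are $M$-roughly isometric for every $M>1$ if and only if $V$ is isometric to $W$ and $a=b$.
\item $X$ and $Y$ are not $1$-roughly isometric.
\end{enumerate}
\end{theorem}

So uniqueness fails for a purely additive error, but any multiplicative slack restores it, in every space. We believe that Part~(ii) is new even on the line.

The unit cubes of the lattice that contain a point of a Poisson process form a site percolation, at bounded distance from the process. Hence we obtain the following answer to Szegedy's question.

\begin{corollary}\label{c:perc}
Give $\Z^d$ any norm, and let $0<p,p'<1$. The sets of open sites of independent site percolations with parameters $p$ and $p'$ are almost surely roughly isometric. If $p=p'$ then they are $M$-roughly isometric for every $M>1$.\qed
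\end{corollary}

The positive statements all come from the next theorem, in which distances are measured in the supremum norm.

\begin{theorem}\label{t:homeo}
Let $d\ge1$ and $\eps,\delta>0$, and let $\kappa$ be sufficiently large. Let $X$ and $Y$ be independent Poisson processes of intensity $\kappa$ in $\R^d$. With probability at least $1-\delta$ there is a homeomorphism $F$ of $\R^d$ such that $F(0)=0$, $\Lip(F-\id)\le\eps$, and the Hausdorff distance between $F(X)$ and $Y$ is at most $3$.
\end{theorem}

Here is why this should be true. Holes of volume $v$ are about $e^{\kappa v/d}$ apart. A map of small distortion can shrink such a hole by a fixed proportion, and holes of the smaller volume are far more common. So the hole finds a partner after a displacement that is tiny compared with the distance to the next hole of its size. The difficulties are that holes form clumps on every scale, that moving one hole moves all the smaller ones near it, and that both processes have to be dealt with together.

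Several ideas are borrowed. From Basu and Sly~\cite{BS} we take the multi-scale strategy: one bounds the tail of the probability that a bad configuration can be matched, with an exponent that decreases from scale to scale, and asks a good region to contain partners for all mildly bad configurations. Related schemes appear in the work of G\'acs~\cite{Gacs}, and a grouping of defects in which mass is lost at each merger in that of Kesten, Sidoravicius and Vares~\cite{KSV}. The idea of altering the volume of an arbitrary set by a bi-Lipschitz map is due, in the plane, to Basu, Sidoravicius and Sly~\cite{BSSexp}. The main difference is that we never cut space into blocks, and so have no block boundaries to fit together. We specify the map only on the defects, and use the Local Lemma and a second moment argument to keep other defects away from them.

The paper is arranged as follows. Section~\ref{s:prelim} contains preliminaries, and Section~\ref{s:shrink} shows how to shrink a hole. In Section~\ref{s:clusters} we organise defects into clusters. Section~\ref{s:requests} defines what it means for a cluster to have a partner, and Section~\ref{s:witness} shows that partners are plentiful. The map is built in Section~\ref{s:build}, and the theorems are deduced in Section~\ref{s:proofs}. We end with some open problems.

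\section{Preliminaries}\label{s:prelim}

Until the proof of Theorem~\ref{t:main} we use the supremum norm $|\cdot|$ on $\R^d$, with closed balls $B(y,r)$. A \emph{dyadic cube} is a set $2^m(z+[0,1]^d)$ with $m\ge0$ and $z\in\Z^d$, and it is a \emph{unit cube} if $m=0$. A unit cube is a \emph{hole} of a point set if it contains no point of the set. The letters $C,C_1,K$ denote constants depending only on $d$.

If $\Lip(h-\id)\le\eps<1$ then $h$ is a homeomorphism of $\R^d$, and $\Lip(h^{-1}-\id)\le\eps/(1-\eps)$. By McShane's formula, applied to each coordinate, a Lipschitz map from a subset of $\R^d$ to $\R^d$ extends to $\R^d$ with the same constant. The extension is periodic if the original map is.

We need the Local Lemma of Erd\H{o}s and Lov\'asz in the following form, which is what its usual proof gives (see~\cite[Lemma 5.1.1]{AS}).

\begin{lemma}\label{l:lll}
Let $\cA$ be a finite family of events, each determined by the restriction of a Poisson process to a set called its support. Write $A\sim B$ if the supports of $A$ and $B$ meet. Suppose that numbers $0\le\pi(A)<1$ satisfy $\Prb(A)\le\pi(A)\prod_{B\sim A}(1-\pi(B))$ for all $A\in\cA$. Then, for every $\cA'\subseteq\cA$,
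\[
\Prb(\text{no event of }\cA\text{ occurs})\ge\Prb(\text{no event of }\cA'\text{ occurs})\prod_{A\in\cA\setminus\cA'}(1-\pi(A)).
\]
\end{lemma}

\section{Shrinking a set}\label{s:shrink}

Put $\theta=2^{-d-1}$.

\begin{lemma}\label{l:shrink}
For every $0<\eps\le1/100$ there is an $\eta\in(0,1/100)$ with the following property. Let $Q$ be a cube, and let $H\subseteq Q$ be measurable with $\theta\le\vol H/\vol Q\le1/2$. Then there is a map $h\colon\R^d\to\R^d$, equal to the identity outside the interior of $Q$, such that $\Lip(h-\id)\le\eps$ and $\vol h(H)\le(1-5\eta)\vol H$.
\end{lemma}
\begin{proof}
We may assume that $Q=[0,1]^d$. Bogovski\u{\i}'s theorem~\cite{Bog} says that any $g\in L^2(Q)$ of mean zero is the divergence of some $u\in W^{1,2}_0(Q;\R^d)$ with $\|\nabla u\|_2\le C\|g\|_2$. Apply it to $g=\vol H-1_H$, and extend $u$ by zero. Then $|\dv u|\le1$ and $\int_H\dv u\le-\theta/2$.

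We make $u$ Lipschitz by the truncation method of Acerbi and Fusco~\cite{AF}. Let $\omega$ be the maximal function of $|\nabla u|$, and let $E$ be the set of $x\in Q$ with
\[
\omega(x)+|u(x)|/\mathrm{dist}(x,\partial Q)>s.
\]
The maximal inequality and Hardy's inequality give $\vol E\le C/s^2$. Outside a null set we have $|u(x)-u(y)|\le C|x-y|(\omega(x)+\omega(y))$. Hence there is a $Cs$-Lipschitz map $v$ that vanishes outside the interior of $Q$ and equals $u$ almost everywhere off $E$. Since $\nabla v=\nabla u$ almost everywhere off $E$,
\[
\int_H\dv v\le-\theta/2+C(s+1)\vol E\le-\theta/4
\]
for a suitable $s=s(d)$.

Now let $h=\id+tv$. Its Jacobian is $1+t\dv v+O(t^2)$. So, for a small $t=t(d,\eps)$, we have $\Lip(h-\id)\le\eps$ and $\vol h(H)\le\vol H-t\theta/8$.
\end{proof}

Let $H$ be a finite set of unit cubes, which we identify with their union. Call a dyadic cube \emph{heavy} if at least a proportion $\theta$ of its volume lies in $H$, and let $U(H)$ be the union of the heavy cubes. Then $U(H)$ increases with $H$, contains $H$, and has volume at most $|H|/\theta$. If $H'$ is the part of $H$ lying in some union of components of $U(H)$, then $U(H')$ is exactly that union.

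A maximal heavy cube has a parent that is not heavy, so at most half of it lies in $H$. We apply Lemma~\ref{l:shrink} in each maximal heavy cube, making choices that commute with translations. This gives a map $h_H$, equal to the identity outside the interior of $U(H)$, with
\begin{equation}\label{e:shrink}
\Lip(h_H-\id)\le\eps,\qquad\vol h_H(H)\le(1-5\eta)|H|.
\end{equation}

\section{Clusters and defects}\label{s:clusters}

Fix $0<\eps\le1/100$ and $\delta>0$. Take $\eta$ from Lemma~\ref{l:shrink}, and put $\nu=\lceil20/\eta\rceil$. Let $k$ be an integer that is large in terms of $d,\eps,\delta$, and let $\kappa$ be large in terms of all these. Set $\lambda_i=2^{(k+i)^2}$ and $L_0=1$, and define scales $L_i<D_i<\rho_i<r_i<R_i<L_{i+1}$ by
\[
D_i=\lambda_iL_i,\quad\rho_i=\lambda_i^\nu D_i,\quad r_i=\lambda_i\rho_i,\quad R_i=\lambda_ir_i,\quad L_{i+1}=\lambda_iR_i.
\]
An \emph{$i$-cell} is a set $L_i(z+[0,1)^d)$ with $z\in\Z^d$. An $(i+1)$-cell contains $N_i=\lambda_i^{(\nu+4)d}$ cells of level $i$. Finally, put
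\[
g_i=(\nu d-1)\log\lambda_i,\qquad\cT_i=8D_i\Z^d\cap B(0,\rho_i).
\]
We shall use the inequalities
\begin{equation}\label{e:scales}
|\cT_i|\ge4^{-d}\lambda_ie^{g_i},\qquad e^{(1+\eta)g_i}\ge N_i^{1+\eta/2},\qquad N_{i+1}\le N_i^{1+\eta/10}.
\end{equation}
We also use freely that, for large $k$, any fixed positive power of $\lambda_i$ exceeds any fixed multiple of $2^i$, uniformly in $i$.

From here to the end of Section~\ref{s:build} we work on the torus $\R^d/L_{J+1}\Z^d$, whose subsets we also regard as periodic subsets of $\R^d$. Nothing in our estimates will depend on $J$.

There are two kinds of \emph{mark}. A \emph{hole mark} is a unit cube, and it has level $0$. For $0\le i<J$, a \emph{shortage mark} of level $i$ is a point of $\rho_i\Z^d$ labelled by $i$. For the moment marks are purely formal objects. Later, a shortage mark will record a place where a process has too few partners to offer. The \emph{body} of a set of marks is the union of its shortage points and $U(H)$, where $H$ is its set of hole marks. Distances and diameters of sets of marks always refer to their bodies.

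\begin{defn}
Let $S$ be a set of marks, and let $H$ be its set of hole marks. The \emph{$i$-clusters} of $S$ and their \emph{costs} are defined recursively.
\begin{itemize}
\item The hole marks in a component of $U(H)$ form a $0$-cluster. Its cost is $(1-4\eta)\kappa$ times their number.
\item A shortage mark of level $i$ forms an $i$-cluster on its own, of cost $g_i+1$.
\item Join two $i$-clusters if they are within distance $L_{i+1}$. The union $G$ of a connected class is an \emph{$i$-group}. It is \emph{small} if its diameter is at most $D_i$. Its \emph{load} is the total cost of its $i$-clusters, minus $g_i$ if it is small. If the load is at most $0$ then $G$ \emph{dies}. Otherwise $G$ is an $(i+1)$-cluster, whose cost is its load plus the number $s(G)$ of $(i+1)$-cells meeting its body.
\end{itemize}
A set of marks is an \emph{$i$-defect} if it is an $i$-cluster of itself.
\end{defn}

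We write $c(A)$ for the cost of a defect, the level being understood. The $i$-cells meeting the body of an $i$-defect $A$ form a connected set, where cells are adjacent if their closures meet, and there are at most $c(A)$ of them.

\begin{lemma}\label{l:monotone}
\begin{enumerate}[(a)]
\item Every $i$-cluster of a set of marks is an $i$-defect, with the same cost.
\item An $i$-defect of diameter greater than $D_i$ is an $(i+1)$-defect. So is a single shortage mark of level $i$.
\item If $S\subseteq S'$ then each $i$-cluster of $S$ is contained in an $i$-cluster of $S'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The history of a cluster involves only its own marks, which gives (a). In both cases of (b) the load is positive.

We prove (c) by induction, together with the statement that the cost of an $i$-cluster of $S'$ is at least the total cost of the $i$-clusters of $S$ inside it. This is clear for $i=0$ and for single shortage marks. Each $i$-group of $S$ lies in an $i$-group $G'$ of $S'$. Let $G_1,\dots,G_n$, with $n\ge1$, be the surviving $i$-groups of $S$ in $G'$. If $G'$ is small then so are all of these, and $g_i$ is subtracted once for $G'$ but $n$ times for them. So, whether or not $G'$ is small, its load is at least the sum of their loads, and it survives. Also, the $G_l$ are more than $L_{i+1}$ apart, so $s(G')\ge\sum_ls(G_l)$.
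\end{proof}

Give a hole mark the weight $e^{-(1-\eta)\kappa}$, and a shortage mark of level $i$ the weight $\exp(-\lambda_i^{1/2})$. Let $\pi(A)$ be the product of the weights of the marks in $A$.

\begin{lemma}\label{l:weight}
For each $i\le J$ and each $i$-cell, the $i$-defects whose bodies meet that cell have total weight at most $N_i^{-3}$.
\end{lemma}
\begin{proof}
Put $m_i=1+\eta+\eta2^{-i}$. We show by induction that the sum of $\pi(A)e^{m_ic(A)}$ over these defects is at most $N_i^{-3}$. A single shortage mark of level $i$ contributes at most $\exp(2g_i+2-\lambda_i^{1/2})\le N_i^{-3}/2$, and a cell contains at most one of them. So it is enough to bound the other terms by $N_i^{-3}/2$.

For $i=0$, there are at most $C^n$ defects with $n$ hole marks, since their bodies are connected and have volume at most $n/\theta$. Each contributes at most $e^{-\eta\kappa n}$, because $(1+2\eta)(1-4\eta)\le1-2\eta$. As $\kappa$ is large, the bound holds.

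Now let $A$ be an $(i+1)$-defect formed from the $i$-defects $A_1,\dots,A_n$. Let $\Sigma$ be the connected set of $(i+1)$-cells meeting its body, and write $s=|\Sigma|$. A connected set of $t$ cells of level $i$ meets at most $C(1+t/\lambda_i)$ cells of level $i+1$, as we see by cutting a walk of length $2t$ through it into pieces of length $\lambda_i$. Therefore
\[
s\le C\sum_l\bigl(1+c(A_l)/\lambda_i\bigr).
\]
Choose $K$ so that the sum of $e^{-Ks}(s+s^2e^s)$, over all connected sets $\Sigma$ containing a given cell, is at most $1$. Since $m_i-m_{i+1}=\eta2^{-i-1}$, the last display gives
\[
\pi(A)e^{m_{i+1}c(A)}\le e^{-Ks}\,\xi(A)\prod_{l=1}^nC_1\pi(A_l)e^{m_ic(A_l)},
\]
where
\[
\xi(A)=\exp\Bigl(-m_{i+1}g_i1_{\{A\text{ is small}\}}-\eta2^{-i-2}\sum_lc(A_l)\Bigr)\le1.
\]
If $n=1$ then $\xi(A)\le N_i^{-1-\eta/2}$. Indeed, for small $A$ this follows from~\eqref{e:scales}, and otherwise $c(A_1)\ge\lambda_i$.

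Fix $\Sigma$, and put $\beta=C_1N_i^{-2}\le1$. By induction, the sum of $C_1\pi(A')e^{m_ic(A')}$ over all $i$-defects $A'$ meeting $\Sigma$ is at most $\beta s$. So the defects $A$ with this $\Sigma$ contribute at most
\[
e^{-Ks}\Bigl(N_i^{-1-\eta/2}\beta s+\sum_{n\ge2}\frac{(\beta s)^n}{n!}\Bigr)\le C_1^2N_i^{-3-\eta/2}e^{-Ks}(s+s^2e^s).
\]
Summing over $\Sigma$ gives at most $C_1^2N_i^{-3-\eta/2}$, which is at most $N_{i+1}^{-3}/2$ by~\eqref{e:scales}.
\end{proof}

\section{Requests and witnesses}\label{s:requests}

For $j<J$, a \emph{$j$-request} is a set of marks that is a dying $j$-group of itself. Every dying $j$-group of any set of marks is a $j$-request. A $j$-request is small, and its $j$-clusters have total cost at most $g_j$.

\begin{lemma}\label{l:count}
Up to translation by $L_{j+1}\Z^d$, there are at most $\exp(\lambda_j^{1/2})$ different $j$-requests.
\end{lemma}
\begin{proof}
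Let $\Gamma_i$ be the total cost of the $i$-clusters of a $j$-request, so $\Gamma_j\le g_j$. For $i<j$ every $i$-group survives and acquires cost at least $1$, so there are at most $\Gamma_{i+1}$ of these groups. Hence $\Gamma_i\le(1+g_i)\Gamma_{i+1}$. There are at most $\Gamma_i$ marks of level $i$. So the number of marks is at most $n=(j+1)\prod_{i\le j}(1+g_i)$, and $\log n=O((j+1)\log(k+j))$. After a translation the marks lie in a fixed cube of side $2L_{j+1}$, so there are at most $(1+(j+2)(3L_{j+1})^d)^n$ requests. Since $\log\lambda_j=(k+j)^2\log2$, the result follows.
\end{proof}

Let $G$ be a $j$-request. Write $G_i$ for the body of the set of its marks of level at most $i$. The \emph{nodes} of $G$ are its $i$-groups for $0\le i<j$, together with its $0$-clusters of hole marks and its shortage marks. They form a forest, in which the children of an $i$-group are its $i$-clusters. Groups of different levels count as different nodes, even if they are equal as sets.

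For each $i$-group $v$ with $i<j$, fix a function $\psi_v$ with values in $[0,1]$ and Lipschitz constant $8/L_{i+1}$, equal to $1$ on the body of $v$ and to $0$ at distance more than $L_{i+1}/4$ from it. We make these choices commute with translations.

\begin{defn}
A \emph{placement} of $G$ with \emph{base} $t\in\Z^d$ is a map
\[
\phi(z)=z+t+\sum_v\psi_v(z)\,t_v,
\]
where the sum is over the groups $v$ just described. Here $t_v\in\cT_i$ if $v$ is a small $i$-group, and $t_v=0$ if $v$ is not small.
\end{defn}

For each $i$ the functions $\psi_v$ have disjoint supports, so
\begin{equation}\label{e:philip}
\Lip(\phi-\id)\le8\sum_i\lambda_i^{-3}.
\end{equation}
On the body of a $0$-cluster of hole marks, $\phi$ is an integer translation. On the body of an $i$-group $v$, it is within $L_i/2$ of the translation by $t+\sum_ut_u$, where $u$ runs over $v$ and its ancestors.

Given sets $P_0\subseteq P_1\subseteq\cdots$, we say that they \emph{cover} a hole mark if it is contained in $P_0$, and that they \emph{cover} a shortage mark of level $l$ if it is within $R_l/2$ of $P_l$. Let $\cA(\phi)$ be the family of all $i$-defects, for $0\le i<j$, that have diameter at most $D_i$, are within $R_i$ of $\phi(G_i)$, and have no mark covered by the sets $\phi(G_0),\phi(G_1),\dots$. A set that qualifies for several values of $i$ is listed once for each.

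We now bring in a point set $Y$. The following definition is by recursion on $j$, which is legitimate because the members of $\cA(\phi)$ contain only marks of level less than $j$.

\begin{defn}
A hole mark is \emph{present} in $Y$ if it is a hole of $Y$. A set of marks is present if all its members are. A placement $\phi$ of a $j$-request $G$ is a \emph{witness} in $Y$ if the following hold.
\begin{enumerate}[\upshape(W1)]
\item For each $0$-cluster $H$ of hole marks of $G$, the set $Y$ has no point in $\phi(h_H(H))$, and has a point in $\phi(h_H(Q))$ for every unit cube $Q\subseteq U(H)$ not belonging to $H$.
\item No member of $\cA(\phi)$ is present in $Y$.
\end{enumerate}
The shortage mark of level $j$ at $y$ is \emph{present} in $Y$ if some $j$-request has no witness whose base translates its body into $B(y,\rho_j+D_j)$.
\end{defn}

Thus (W1) asks for a shrunken copy of the holes of $G$, and (W2) asks that $Y$ have no defects of its own near this copy.

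The \emph{support} of a hole mark is the cube itself, and the support of the shortage mark of level $j$ at $y$ is $B(y,2\rho_j)$. By induction, the presence of a mark depends only on the part of $Y$ in its support. Indeed, the support of a member of $\cA(\phi)$ of level $i$ is within $2R_i$ of $\phi(G_i)$. So the existence of a witness with base $t$ depends only on the part of $Y$ within $L_j$ of $G_j+t$.

\section{Witnesses are plentiful}\label{s:witness}

In this section $Y$ is a Poisson process of intensity $\kappa$ on the torus.

\begin{proposition}\label{p:witness}
The following hold for each $j<J$.
\begin{enumerate}[(a)]
\item For every $j$-request and every $t\in\Z^d$, the probability that there is a witness with base $t$ is at least $e^{-g_j}$.
\item A shortage mark of level $j$ is present with probability at most $\exp(-\lambda_j^{3/4})$.
\item A set $A$ of marks of level at most $j$ is present with probability at most $2^{-|A|}\pi(A)$.
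\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $j$, so we assume (c) for sets of marks of level less than $j$. Most of the work is in (a). Fix a $j$-request $G$ and a base $t$.

\smallskip\noindent\emph{One placement.}
Let $\phi$ be a placement. By~\eqref{e:shrink}, and as $\kappa$ is large, the condition (W1) for a $0$-cluster $H$ has probability at least
\begin{equation}\label{e:copy}
e^{-(1-5\eta)\kappa|H|}\,2^{-|H|/\theta}\ge e^{-c(H)}.
\end{equation}
These conditions are independent of each other. They are also independent of the events in (W2), which involve no covered marks.

We claim that Lemma~\ref{l:lll} applies, with the weights $\pi$, to the events that the members of $\cA(\phi)$ are present. Let $\alpha$ be a mark of level $l$ in one of these defects. Consider the members of $\cA(\phi)$ of level $i$ whose supports meet that of $\alpha$. If $i<l$ there are none: their supports are within $L_l$ of $\phi(G_l)$, whereas $\alpha$ is an uncovered shortage mark, and so is more than $R_l/2$ from $\phi(G_l)$. If $i\ge l$, each of them is within $4\rho_i$ of $\alpha$, and so meets one of at most $N_i$ cells of level $i$. By Lemma~\ref{l:weight}, the total weight over all $i$ is at most $\sum_iN_i^{-2}\le1/4$. All weights are at most $1/2$, so
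\[
\prod_{B\sim A}(1-\pi(B))\ge e^{-|A|/2}\ge2^{-|A|}
\]
for each $A\in\cA(\phi)$. The claim now follows from (c). In particular, $\phi$ is a witness with positive probability.

We attach each condition in the definition of a witness to a node. The condition (W1) for $H$ is attached to $H$. The absence of a member of $\cA(\phi)$ of level $i$ is attached to an $i$-group $v$ whose image under $\phi$ is within $R_i$ of it. The defects attached to $v$ all meet a set of $4^ds(v)$ cells of level $i+1$. By Lemma~\ref{l:weight} their total weight is at most $4^ds(v)N_i^{-2}\le s(v)/16$. So, by Lemma~\ref{l:lll}, omitting the conditions attached to a set of groups $v$ multiplies the probability of (W2) by at most $\exp(\sum_vs(v)/8)$.

\smallskip\noindent\emph{Two placements.}
Let $\phi$ and $\phi'$ be placements with base $t$ and shifts $t_v$ and $t'_v$. Let $E$ and $E'$ be the events that they are witnesses. Call a node \emph{shared} if $t_u=t'_u$ for all its proper ancestors $u$. Call a shared group $v$ \emph{split} if $t_v\ne t'_v$. Each node that is not shared is a proper descendant of exactly one split group.

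Let $E_0$ be the event that (W1) holds for all shared $0$-clusters of hole marks; this is the same event for both placements. Let $E_1$ and $E_1'$ be the events that all conditions attached to non-shared nodes hold, for $\phi$ and $\phi'$ respectively. We claim that $E_0$, $E_1$ and $E'_1$ are independent.

Suppose that $v$ is a split $i$-group. For $\phi$, the conditions attached to its proper descendants depend only on the region within $L_i$ of the translate of its body by $t+\sum_ut_u$, where $u$ runs over $v$ and its ancestors. There is a similar region for $\phi'$. These two regions are disjoint, since $v$ is small and $|t_v-t'_v|\ge8D_i$.

Now let $v'$ be another split group, of level at most $i$, or else a shared $0$-cluster of hole marks. It lies in an $i$-group other than $v$. Let $l$ be the largest level less than $j$ at which $v$ and $v'$ lie in different $l$-groups, so $l\ge i$. Their distance exceeds $L_{l+1}$. Their ancestors above level $l$ are common, and have the same shifts in both placements, while the remaining shifts move each of them by at most $2\rho_l$. So the regions belonging to $v$ and $v'$ are disjoint, whichever placements are used. This proves the claim.

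It follows that $\Prb(E\cap E')\le\Prb(E_0)\Prb(E_1)\Prb(E_1')$. On the other hand, our estimate for one placement gives
\[
\Prb(E)\ge\Prb(E_0)\Prb(E_1)\exp\Bigl(-\sum_{v\text{ a shared group}}s(v)/8\Bigr),
\]
and similarly for $E'$. Give each $0$-cluster $H$ of hole marks the \emph{charge} $c(H)$, each group $v$ the charge $s(v)/4$, and each shortage mark the charge $0$. Using~\eqref{e:copy}, we obtain
\begin{equation}\label{e:ratio}
\frac{\Prb(E\cap E')}{\Prb(E)\Prb(E')}\le\exp(\text{total charge of the shared nodes}).
\end{equation}

\smallskip\noindent\emph{Averaging.}
Choose $\phi$ and $\phi'$ independently and uniformly. For a node $v$, let $Z(v)$ be the expected exponential of the total charge of the shared nodes among $v$ and its descendants, given that $v$ is shared. We show by induction that $Z(v)\le e^{c(v)}$, where an $i$-group is given its cost as an $(i+1)$-cluster.

This is clear if $v$ has no children. Let $v$ be an $i$-group whose children have total cost $\Gamma$. If $v$ is not small then $Z(v)\le e^{s(v)/4+\Gamma}\le e^{c(v)}$. If it is small then $\Gamma>g_i$, because $v$ survives. Its children are shared with probability $1/|\cT_i|\le e^{-g_i}$, and otherwise none of its proper descendants is shared. Hence
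\[
Z(v)\le e^{s(v)/4}(1+e^{\Gamma-g_i})\le e^{s(v)+\Gamma-g_i}=e^{c(v)}.
\]

The roots of the forest are the $j$-clusters of $G$, and their total cost is at most $g_j$. So the average of the left side of~\eqref{e:ratio} is at most $e^{g_j}$. This says that the average over $\phi$ of the random variables $1_E/\Prb(E)$, which has mean $1$, has second moment at most $e^{g_j}$. By the Cauchy--Schwarz inequality it is positive with probability at least $e^{-g_j}$, proving (a).

\smallskip
For (b), fix $y$ and a $j$-request, and let $x$ be a lattice point in its body. The bases in $y-x+\cT_j$ all translate the body into $B(y,\rho_j+D_j)$, and they give independent trials. By (a) and~\eqref{e:scales}, all these trials fail with probability at most $\exp(-4^{-d}\lambda_j)$. Requests that differ by a vector in $L_{j+1}\Z^d$ give the same event, so Lemma~\ref{l:count} yields (b).

For (c), split the shortage marks of each level $l$ into $8^d$ classes according to their positions modulo $8\rho_l$. Within a class the marks are present independently, and so are the hole marks. Apply H\"older's inequality, with weight $1-\eta/2$ for the hole marks and weight $\eta2^{-l-2}8^{-d}$ for each class of level $l$. These weights sum to at most $1$. Each hole mark then contributes a factor $e^{-(1-\eta/2)\kappa}$, and each shortage mark a factor at most $\exp(-\eta2^{-l-2}8^{-d}\lambda_l^{3/4})$. In each case this is at most half the weight of the mark.
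\end{proof}

\section{Building the map}\label{s:build}

This section is deterministic. Let $X$ and $Y$ be finite subsets of the torus, viewed as periodic subsets of $\R^d$.

\begin{proposition}\label{p:build}
Suppose that no $J$-defect is present in $X$ or $Y$, and that for $i<J$ no $i$-defect present in $X$ or $Y$ is within $R_i$ of the origin. Then there is a homeomorphism $F$ of $\R^d$ with $F(0)=0$ and $\Lip(F-\id)\le10\eps$ such that the Hausdorff distance between $F(X)$ and $Y$ is at most $3$.
\end{proposition}

We shall specify the map a little at a time. A \emph{pin} is a pair $(x,y)\in\R^d\times\R^d$ together with a level; we call $x$ and $y$ its \emph{ends}, on the $X$ side and the $Y$ side. Our sets of pins are invariant under simultaneous translation of both ends by $L_{J+1}\Z^d$. Such a set has \emph{slope} at most $\Lambda$ if any two of its pins satisfy
\begin{equation}\label{e:slope}
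|(y-x)-(y'-x')|\le\Lambda\,|(x+y)-(x'+y')|.
\end{equation}
This condition is symmetric in the two sides.

Suppose that $\Lambda\le\eps/3$. We can extend $y-x$ to a periodic $\Lambda$-Lipschitz function of $x+y$. This gives a homeomorphism $f$, which we call an \emph{extension} of the pins, whose graph contains the pins and satisfies~\eqref{e:slope}. Both $f-\id$ and $f^{-1}-\id$ have Lipschitz constant at most $\eps$.

We record how the slope changes when pins are added near the graph of $f$. Suppose that $|y-f(x)|\le p$, $|y'-f(x')|\le p$ and $|x-x'|\ge q\ge100p$. Then~\eqref{e:slope} holds with an additive error of at most $4p$, and $|(x+y)-(x'+y')|\ge q$. Hence
\begin{equation}\label{e:add}
(x,y)\text{ and }(x',y')\text{ satisfy \eqref{e:slope} with constant }\Lambda+4p/q.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:build}]
On either side, let $P_i$ be the set of ends of the pins of level at most $i$. A mark on that side is \emph{live} if it is present and is not covered by the sets $P_i$. Adding pins can only reduce the set of live marks.

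We proceed in stages $j=J-1,J-2,\dots,0$. At stage $j$ we disregard all marks of level greater than $j$. At the start of that stage every pin will have level at most $j$, and on each side the following will hold.
\begin{enumerate}[(A)]
\item There is no $(j+1)$-defect of live marks.
\item For $i\le j$, no $i$-defect of live marks is within $R_i$ of $P_i$.
\end{enumerate}
We begin with the pin $(0,0)$, of level $0$, and its periodic copies. Then (A) and (B) hold for $j=J-1$ by hypothesis.

Consider stage $j$, and call the pins that exist at its start \emph{old}. On each side, form the $j$-groups of the set of live marks. By (A) they all die, so they are $j$-requests. The requests on one side are more than $L_{j+1}$ apart and, by (B), they are more than $R_j$ from the ends of all old pins. Moreover, (A) and Lemma~\ref{l:monotone}(b) show that
\begin{equation}\label{e:supply}
\text{a shortage mark of level $j$ more than $R_j/2$ from all old ends is not present.}
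\end{equation}

\smallskip\noindent\emph{Serving the requests of $X$.}
Let $f$ be an extension of the old pins. For each request $G$ on the $X$ side take a point $x$ of its body. Choose $y\in\rho_j\Z^d$ within $11r_j$ of $f(x)$ and at least $5r_j$ from every request on the $Y$ side. This is possible since at most one of those requests is near $f(x)$. The point $y$ is more than $R_j/2$ from the old ends on its side. So, by~\eqref{e:supply}, $G$ has a witness $\phi$ in $Y$ that maps its body into $B(y,2\rho_j)$.

Add the pins $(z,\phi(z))$ for all $z$ in the body of $G$. They have level $0$ on the unit cubes of the body, which we now call \emph{pinned}, as we do their images. A shortage point gives a pin with the level of its mark. All these pins satisfy $|\phi(z)-f(z)|\le12r_j$.

\smallskip\noindent\emph{Serving the requests of $Y$.}
Let $f'$ be an extension of the pins we now have. Each request $G$ on the $Y$ side is at least $4r_j$ from all their ends. Take a point $y$ of its body, and let $x$ be a point of $\rho_j\Z^d$ nearest to $f'^{-1}(y)$. This point is more than $R_j/2$ from the old ends on its side. So~\eqref{e:supply} gives a witness $\phi$ in $X$ that maps the body of $G$ into $B(x,2\rho_j)$. Add the pins $(\phi(z),z)$, with levels as before. They satisfy $|\phi(z)-f'^{-1}(z)|\le4\rho_j$.

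\smallskip\noindent\emph{The slope.}
By~\eqref{e:philip}, two pins from the same request satisfy~\eqref{e:slope} with constant $\sum_i\lambda_i^{-1}$. For all other pairs we use~\eqref{e:add}, with $(p,q)=(12r_j,R_j)$ in the first round, and with $(p,q)=(4\rho_j,4r_j)$ and the sides exchanged in the second. So the slope never exceeds $53\sum_i\lambda_i^{-1}\le\eps/3$. Note also that, on each side, the ends arising from a request are disjoint from all the other ends.

\smallskip\noindent\emph{The conditions at the next stage.}
Every mark of every request is now covered. Any $j$-defect that is now live was live at the start of the stage, and so lies in a request by Lemma~\ref{l:monotone}(c). This is impossible, which proves (A) with $j-1$ in place of $j$.

For (B), suppose that $i<j$ and that some live $i$-defect $A$ is within $R_i$ of the end of a pin of level at most $i$. This pin cannot be old, so it comes from a request $G$ with witness $\phi$.

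Suppose first that $G$ is on the same side as $A$. By Lemma~\ref{l:monotone}(c), $A$ lies in an $i$-cluster of the set of marks that were live at the start of the stage. This cluster is within $L_{i+1}$ of an $i$-cluster of $G$, so the two belong to the same $i$-group. That group is part of $G$. So the marks of $A$ are covered, a contradiction.

Suppose instead that $G$ is on the other side. Let $i'\ge i$ be least such that $A$ has diameter at most $D_{i'}$. By Lemma~\ref{l:monotone}(b), $A$ is an $l$-defect for $i\le l\le i'$. There is no live $j$-defect, so $i'<j$. The $i'$-defect $A$ is within $R_{i'}$ of $\phi(G_{i'})$, and its marks, being live, are present and are not covered by the sets $\phi(G_l)$. This contradicts (W2).

If $j>0$ we now delete the pins of level $j$. This does not affect which marks of lower level are live, so stage $j-1$ can begin.

\smallskip\noindent\emph{The final map.}
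After stage $0$ there is no live $0$-defect. A live hole mark would be one, so every hole of $X$ and of $Y$ is pinned. Also, every hole of $X$ in the body of a request of $X$ belongs to that request, since it was live when the request was formed; the same is true for $Y$.

Let $f$ be an extension of the final pins. It maps the pinned cubes on the $X$ side onto those on the $Y$ side. Let $h_X$ be the map that equals $h_H$ on $U(H)$ for each $0$-cluster $H$ of hole marks in a request of $X$, and equals the identity elsewhere. Define $h_Y$ similarly, and put
\[
F=h_Y^{-1}\circ f\circ h_X.
\]
Then $F(0)=0$ and $\Lip(F-\id)\le10\eps$. Let $x\in X$. There are three cases.

If $x$ is in a pinned cube $Q$ of a request of $X$, with witness $\phi$, then $Q$ is not a hole. The point $F(x)$ lies in $\phi(h_X(Q))$, which contains a point of $Y$ by (W1).

If $x$ is in the image of the pinned cubes of a request of $Y$, with witness $\phi$, then $x\in\phi(h_Y(Q))$ for one of these cubes $Q$. By (W1), $Q$ is not a hole of $Y$, and $F(x)\in Q$.

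Otherwise $F(x)=f(x)$ lies in a unit cube that is not pinned, and so is not a hole of $Y$.

In each case $F(x)$ is within $2$ of $Y$. The same argument shows that $F^{-1}(y)$ is within $2$ of $X$ for each $y\in Y$, and so $y$ is within $3$ of $F(X)$.
\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:homeo}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:homeo}]
It is enough to prove the result for $\eps\le1/100$, with $10\eps$ in the conclusion. Let $X_J$ and $Y_J$ be the periodic extensions of the parts of $X$ and $Y$ in $[-L_{J+1}/2,L_{J+1}/2)^d$. These are Poisson processes on the torus.

By Proposition~\ref{p:witness}(c), a defect $A$ is present with probability at most $\pi(A)$. The torus consists of $N_J$ cells of level $J$, and $B(0,R_i)$ meets at most $N_i$ cells of level $i$. So, by Lemma~\ref{l:weight}, the hypotheses of Proposition~\ref{p:build} fail for $X_J$ and $Y_J$ with probability at most $2\sum_iN_i^{-2}\le\delta$.

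Hence, with probability at least $1-\delta$, we obtain a map $F_J$ for infinitely many $J$. These maps fix $0$ and are uniformly bi-Lipschitz, so along a subsequence they and their inverses converge locally uniformly. On any bounded set, $X_J$ and $Y_J$ eventually agree with $X$ and $Y$. So the limit has the required properties.
\end{proof}

To show that rough isometries with small constants cannot exist, we look at isolated points.

\begin{lemma}\label{l:necessary}
In the setting of Theorem~\ref{t:main}, the following holds almost surely. If $X$ and $Y$ are $M$-roughly isometric, then $V$ and $W$ have the same dimension $d$, there is a linear bijection $T\colon V\to W$ with $\|T\|,\|T^{-1}\|\le M$, and $M^{-d}\le a/b\le M^d$. Moreover, $M\ne1$.
\end{lemma}
\begin{proof}
Let $f\colon X\to Y$ be an $M$-rough isometry with additive constant $C$. Almost surely the distance from $z$ to $X$ is $o(\|z\|)$ as $z\to\infty$, and similarly for $Y$. So a subsequence of the maps $z\mapsto f(Rz)/R$, defined on $X/R$, converges as $R\to\infty$ to an $M$-bi-Lipschitz bijection $V\to W$. The dimensions therefore agree. By Rademacher's theorem this bijection has a point of differentiability, and the derivative there is the required $T$.

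In the remaining statements it suffices to consider a fixed rational $M$ and a fixed integer $C$. Fix $0<\zeta<1$. For $R$ a large power of $2$, define $r$ by $ar^d=(d-\zeta)\log R$. The ball of radius $R$ about the origin of $V$ contains $R^{d-o(1)}$ disjoint balls of radius $r+1$. Independently, with probability $R^{-d+\zeta-o(1)}$, each of these contains exactly one point of $X$, and this point is within $1$ of its centre. So almost surely, for all large $R$, there is a point $x_R\in X$ with $\|x_R\|\le R$ that has no other point of $X$ within distance $r$. We choose it without looking at $Y$.

Call $y\in Y$ \emph{lonely} if $Y$ has no point $y'$ with $C<\|y'-y\|<r/M-2C$. Every point of $Y$ is within $C$ of $f(X)$, so $f(x_R)$ is lonely. Also $\|f(x_R)\|\le2MR$ for large $R$. The expected number of lonely points per unit volume is
\[
R^{-(d-\zeta)b/(aM^d)+o(1)}.
\]
If $b>aM^d$ and $\zeta$ is small, then the expected number of lonely points of norm at most $2MR$ tends to $0$. So almost surely there is no such $f$. Thus $b\le aM^d$, and by symmetry $a\le bM^d$.

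Finally, suppose that $M=1$, so that $a=b$. Increasing $C$ if necessary, we may assume that $\bigl|\|f(x)\|-\|x\|\bigr|\le C$ for all $x\in X$. Then $f(x_R)$ lies in a shell of volume $O(R^{d-1})$ that is determined by $X$. With $\zeta=1/4$, the expected number of lonely points in this shell is at most $R^{-3/4+o(1)}$. So again there is almost surely no such $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemma~\ref{l:necessary} gives Part~(iii) and the necessity of the condition in Part~(i). It also gives the necessity in Part~(ii): as $M\to1$, a subsequence of the maps $T$ converges to an isometry.

For the converses, let $T\colon V\to W$ be a linear bijection such that $T(X)$ has the same intensity as $Y$. Such a map exists whenever the dimensions agree, and under the conditions of Part~(ii) it can be taken to be an isometry. Identify $W$ with $\R^d$, and fix $\eps>0$.

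The condition $\Lip(F-\id)\le\eps$ is unchanged by conjugating $F$ with a dilation, and a dilation makes the intensity as large as we wish. So Theorem~\ref{t:homeo}, with $\delta$ tending to $0$, shows that almost surely there is such an $F$ for which $F(T(X))$ is at finite Hausdorff distance from $Y$. In the norm of $W$, the bi-Lipschitz constant of $F$ tends to $1$ as $\eps\to0$. Sending each $x\in X$ to a point of $Y$ nearest to $F(Tx)$, we conclude that almost surely $X$ and $Y$ are $M$-roughly isometric for every $M>\max(\|T\|,\|T^{-1}\|)$.
\end{proof}

\section{Further Results and Open Problems}

By Fubini's theorem, Theorem~\ref{t:main} provides a coarse counterpart of the Rado graph. For each $d$ there is a single discrete metric space to which every Poisson process, in every $d$-dimensional normed space, is almost surely roughly isometric.

Our proof also finds the best constant for two processes in the same space. Taking $T$ to be a dilation and comparing with Lemma~\ref{l:necessary}, we see that the infimum of the possible values of $M$ is almost surely $\max(a/b,b/a)^{1/d}$. For different spaces our upper and lower bounds need not agree.

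\begin{question}
Is the infimum of the possible values of $M$ always equal to the least value of $\max(\|T\|,\|T^{-1}\|)$ over linear maps $T$ that carry the intensity of $X$ to that of $Y$?
\end{question}

We have measured distances using the norm throughout, and Ab\'ert's original question concerns the graph distance. In that setting the local defects include long detours and dead ends, and we do not know of any substitute for Lemma~\ref{l:shrink} that would make them cheaper to copy.

\begin{question}
Take two independent supercritical random geometric graphs on Poisson processes in a normed space of finite dimension at least $2$. Are their infinite components, with the graph distance, almost surely roughly isometric?
\end{question}

\end{document}
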